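\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\inprod}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\id}{id}

\title[The averaged Weyl remainder of a polygon]{Almost periodicity of the averaged Weyl remainder of a polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Strichartz conjectured that the mean over $[0,E]$ of the remainder in the three-term Weyl law of a flat surface behaves like $E^{-1/4}$ times an almost periodic function of $\sqrt E$. We prove this for every plane polygon, and we express the almost periodic function as a sum over cylinders of periodic billiard trajectories. Our error term is $o(E^{-1/4})$, with a power saving for rational polygons; the conjectured $O(E^{-1/2})$ is not obtained. The result extends to all Riesz means of order greater than $1/2$.
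\end{abstract}
\maketitle

\section{Introduction}
A basic principle of semiclassical analysis is that the eigenvalues of a domain fluctuate around Weyl's law at frequencies given by the lengths of the periodic billiard trajectories. Let $P\subset\R^2$ be a simple polygon, not necessarily convex, with interior angles $\alpha_i$. Let $N(E)$ be the number of its Dirichlet or Neumann eigenvalues not exceeding $E$. The smooth part of $N(E)$ is
\[
N_0(E)=\frac{\abs{P}}{4\pi}E\mp\frac{\abs{\partial P}}{4\pi}\sqrt E+\sum_i\frac{\pi^2-\alpha_i^2}{24\pi\alpha_i},\qquad E\ge0,
\]
with the upper sign in the Dirichlet case. We put $N_0(E)=0$ for $E<0$.

For the square, the study of $N-N_0$ is the Gauss circle problem, and the principle is made exact by the Hardy--Vorono\"i formula. For other polygons, sums over periodic orbits were proposed by Richens and Berry \cite{RB}, and corrections due to diffraction at the vertices were studied by Bogomolny, Pavloff and Schmit \cite{BPS}. Hillairet \cite{Hi} determined the singularities that individual orbits, diffractive or not, create in the wave trace. To pass from there to the counting function one must control all orbits at once, up to lengths that grow like a power of $E$.

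\subsection{The averaged remainder}
Strichartz \cite{St} introduced the mean
\[
A(E)=\frac1E\int_0^E\bigl(N(x)-N_0(x)\bigr)\,dx .
\]
He conjectured, for flat surfaces and in particular for polygons, that
\begin{equation}\label{conj}
A(E)=E^{-1/4}g(\sqrt E)+O(E^{-1/2}),
\end{equation}
where $g$ is uniformly almost periodic with mean value zero. He verified this in examples with an explicit spectrum. More generally one considers the Riesz means
\[
D_\gamma(\lambda)=\int(\lambda^2-E)_+^\gamma\,d(N-N_0)(E),\qquad\text{so that}\quad D_1(\lambda)=\lambda^2A(\lambda^2).
\]
Criner, M\aa rdby and Shapiro \cite{CMS} have recently given complete expansions of the Riesz means of the integrable polygons, that is, rectangles and three special triangles. For general polygons Frank and Larson \cite[Section 6]{FL}, following earlier work of Fedosov, obtained three-term asymptotics for $\gamma>1$. At $\gamma=1$ their estimate gives $A(E)=O(1)$.

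\subsection{Asymptotics of the Riesz means}
Let $X$ be the flat sphere obtained by gluing two copies of $P$ along the boundary, and let $\Sigma\subset X$ be the set of vertices. A closed geodesic in $X\setminus\Sigma$ lies in a maximal family of parallel closed geodesics. Such a family is an immersed Euclidean \emph{cylinder} $C$, which we take to be unoriented. We write $\ell_C$ for its primitive circumference, and $\abs C$ for its circumference times its width. Define
\begin{equation}\label{gdef}
g_\gamma(\lambda)=\frac{2^{\gamma-1/2}\,\Gamma(\gamma+1)}{\pi^{3/2}}\sum_C\sum_{n\ge1}\frac{\abs C}{(n\ell_C)^{\gamma+3/2}}\cos\Bigl(n\ell_C\lambda-\frac{\pi\gamma}2-\frac{3\pi}4\Bigr).
\end{equation}
We call $P$ \emph{rational} if all $\alpha_i/\pi$ are rational.

\begin{thm}\label{main}
Let $P$ be any polygon, with Dirichlet or Neumann conditions, and let $\gamma>1/2$.
\begin{enumerate}[label=(\roman*)]
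\item The series \eqref{gdef} converges absolutely and uniformly, and
\[
D_\gamma(\lambda)=\lambda^{\gamma+1/2}\bigl(g_\gamma(\lambda)+o(1)\bigr)\qquad\text{as }\lambda\to\infty .
\]
\item If $P$ is rational, the term $o(1)$ is $O(\lambda^{-\eta})$ for some $\eta=\eta(\gamma)>0$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
For every polygon we have
\[
A(E)=E^{-1/4}g_1(\sqrt E)+o(E^{-1/4}),
\]
and $g_1$ is uniformly almost periodic with mean value zero. It is non-zero if and only if $P$ has a periodic billiard trajectory avoiding the vertices. In that case $N(E)-N_0(E)=\Omega_\pm(E^{1/4})$.
\end{cor}

\begin{rem}
Corollary \ref{cor} establishes the order of magnitude and the almost periodic main term in \eqref{conj}. We do not prove the error term $O(E^{-1/2})$, and we do not know whether it holds in general.
\end{rem}

The convergence of \eqref{gdef} comes from the following estimate. For rational polygons it follows from Masur's theorem \cite{Ma}; see also Vorobets \cite{Vo}.

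\begin{thm}\label{area}
For every polygon and all $L\ge1$ we have $\sum_{n\ell_C\le L}\abs C\ll L^2$, where the sum is over pairs $(C,n)$.
\end{thm}

For the square this sum has order $L^2$, so absolute convergence of \eqref{gdef} fails at $\gamma=1/2$.

\subsection{The behavior of waves near the vertices}
A wave of frequency $\lambda$ travelling a distance $L$ cannot be kept narrower than the Fresnel scale $s=(L/\lambda)^{1/2}$. We remove the waves that come about this close to a vertex by adding a complex absorbing potential, a device familiar from scattering theory. This changes the resolvent by an operator of rank roughly $\lambda s$. The remaining waves follow geodesics, and their contribution is bounded by the measure of the geodesics that almost close up, as in the work of Canzani and Galkowski \cite{CG} on smooth manifolds.

Both quantities turn out to have the size of the main term. We therefore need a second argument, which gives asymptotics, and for irrational polygons it applies only to bounded $L$. For the two ranges to meet, the first argument must not lose even a logarithm of $\lambda$. This is achieved in Theorem \ref{long}.

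In Section 2 we count geodesics that almost close up and prove Theorem \ref{area}. In Section 3 we express traces through wave packets. Section 4 bounds the contribution of long geodesics, and Section 5 computes that of short ones. In Section 6 we prove Theorem \ref{main} and Corollary \ref{cor}.

Implied constants may depend on $P$, $\gamma$, $\e$ and on fixed cut-off functions. An estimate containing the exponent $Q$ holds for every $Q>0$, with a constant depending on $Q$. We call a quantity \emph{negligible} if it is $O(\lambda^{-Q})$.

\section{Counting geodesics that almost close up}
Let $\sigma$ be the involution of $X$ that exchanges the two copies of $P$. Throughout, $\iota$ denotes either $\id$ or $\sigma$. Let $d(x)$ be the distance from $x$ to $\Sigma$. We write $\rho=(y,\theta)$ for unit tangent vectors and $\Phi_\ell$ for the geodesic flow, which preserves $dy\,d\theta$. Let $c_\ell(\rho)$ be the minimum of $d$ along the geodesic of length $\ell$ starting at $\rho$. If $c_\ell(\rho)>0$, the exponential map at $y$ extends to a local isometry $\dev$ from the $c_\ell(\rho)$-neighborhood of $[0,\ell]\theta\subset\R^2$ into $X$.

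We triangulate both copies of $P$ by diagonals. The following facts hold for $L\ge1$ and $a>0$.
\begin{enumerate}[label=(G\arabic*)]
\item There is $\kappa\in(0,1/100)$ such that the disc of radius $3\kappa d(x)$ about any point $x$ is Euclidean.
\item A geodesic of length $L$ spends time $O(aL)$ in any ball of radius $a$.
\item The set of $\rho$ with $c_L(\rho)\le a$ has measure $O(aL)$.
\item A geodesic of length $L$ crosses $O(L)$ edges, and consecutive crossings are at bounded distance.
\end{enumerate}
Indeed, a short geodesic lies in a Euclidean disc or in a cone, and in a cone it subtends an angle less than $\pi$ at the apex. This gives (G2) and (G4). The flux of geodesics through a circle of radius $a$ about a vertex is $O(a)$, which gives (G3).

Let $S(L)$ be one plus the number of saddle connections, that is, geodesics joining two points of $\Sigma$, of length at most $L$. It is finite by (G4). If $P$ is rational, then $S(L)\ll L^2$ by Masur's theorem \cite{Ma}. The boundary of a cylinder consists of saddle connections, and each side of a saddle connection bounds at most one cylinder. Hence there are $O(S(L))$ cylinders with $\ell_C\le L$.

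\subsection{Words}
We code a geodesic by the edges it crosses, together with the sense of each crossing. A word $W$ that occurs in this way determines a chain of triangles, which we unfold into the plane. An oriented line represents a geodesic with code $W$ exactly when the left endpoints of the unfolded edges lie strictly to its left and the right endpoints strictly to its right. These conditions are linear in the coefficients of the line. Hence the directions of such lines form an arc, whose length we call $\Theta(W)$. The next lemma is of the same nature as the averaging formulas of Gutkin and Rams \cite{GR}.

\begin{lem}\label{words}
We have $\sum_{\abs W=n}\Theta(W)\ll n$.
\end{lem}
\begin{proof}
Given $W$ and a direction in its arc, slide a line with this direction to the left until it first meets a left endpoint. This produces a point of $\Sigma$ and a ray leaving it, and the ray depends on the direction in a piecewise isometric way. Conversely, fix the ray. All parallel geodesics sufficiently close to it on its right have the same $n+O(1)$ letters before and after they pass the vertex, and $W$ occupies one of $O(n)$ positions in this word. The sum is therefore at most $O(n)$ times the total cone angle of $X$.
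\end{proof}

\subsection{The measure of the near returns}
For unit vectors based in a common disc as in (G1) we put
\[
\delta_L(\rho,\rho')=\abs{y-y'}+L\abs{\theta-\theta'}.
\]

\begin{prop}\label{rec}
There is a constant $M$ such that, for all $L\ge1$ and $a>0$, the set of $(\rho,\ell)$ satisfying
\begin{equation}\label{near}
L\le\ell\le4L,\qquad c_\ell(\rho)\ge Ma,\qquad\delta_L(\Phi_\ell\rho,\iota\rho)\le a
\end{equation}
has measure $O(a^2L)$.
\end{prop}
\begin{proof}
Since $d$ is bounded, we may assume that $a\ll1/M$. After time $r$ the geodesics starting at $\Phi_\ell\rho$ and $\iota\rho$ are at $\delta_L$-distance at most $(1+r/L)a$, as long as this is small compared with the distance of the second one to $\Sigma$. Fix a large constant $B$. Advancing in steps of length $\ell$ we find, for $M$ large in terms of $B$, that
\begin{equation}\label{shadow}
c_{BL}(\rho)\ge Ma/2,\qquad\delta_L(\Phi_{\ell+r}\rho,\iota\Phi_r\rho)\le(1+B)a\quad(0\le r\le BL).
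\end{equation}
In particular $\delta_{2L}(\Phi_{2\ell}\rho,\rho)\ll a$. So the case $\iota=\sigma$ follows from the case $\iota=\id$ after enlarging $M$, and we assume $\iota=\id$.

A geodesic passing through a triangle meets at least one of the two sides at an angle bounded below. Flowing $\rho$ for a bounded time we therefore reach a vector $\rho_1=(x,\theta_1)$ which is based on an edge and uniformly transversal to it. By \eqref{shadow}, after a further time $\ell+O(a)$ the geodesic crosses the same edge at a vector $\rho_2$ with $\delta_L(\rho_1,\rho_2)\ll a$. Let $W$ be the word read from $\rho_1$ up to, but not including, $\rho_2$, so that $\abs W\ll L$. Let $Z_W$ be the set of all $\rho_1$ that arise with a given $W$. The measure we want is
\begin{equation}\label{section}
\ll a\sum_W\abs{Z_W},
\end{equation}
where $\abs{Z_W}$ refers to $dx\,d\theta_1$.

By \eqref{shadow} no vertex comes between the geodesics starting at $\rho_1$ and $\rho_2$. If $B$ is large, their first $3\abs W$ letters therefore agree, and the code of $\rho_1$ begins with $W^4$. Write $W=\omega^m$ with $\omega$ primitive, and let $q$ be the power of $2$ with $q\le\abs\omega<2q$. Let $\omega^*$ consist of the first $4q$ letters of $\omega\omega\omega\cdots$. We claim that
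\begin{equation}\label{ZW}
\abs{Z_W}\ll\frac aL\,q\,\Theta(\omega^*).
\end{equation}

For fixed $x$ the unfolded geodesic must pass within $O(a)$ of the copy of $x$ at the far end of the chain, which is at distance at least $L/2$. This confines $\theta_1$ to an interval of length $O(a/L)$. Next take two elements of $Z_W$ whose base points are at distance $b$. The corresponding lines have code $\omega^*$, and the chain of $\omega^*$ has diameter $O(q)$. Let $c_0$ be a small constant. If the two directions differ by at least $c_0b/q$, then $\Theta(\omega^*)\ge c_0b/q$. Otherwise the two lines stay at distance $\gg b$ along the whole chain. A line between them can then be tilted by an angle $\gg b/q$ without changing its code. In both cases $b\ll q\Theta(\omega^*)$, and \eqref{ZW} follows.

By the theorem of Fine and Wilf \cite{FW}, a word of length at least $p+p'$ with periods $p$ and $p'$ has period $\gcd(p,p')$. Hence, for given $q$, the word $\omega^*$ determines $\omega$. There are $O(L/q)$ choices of $m$. By Lemma \ref{words}, the quantity \eqref{section} is
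\[
\ll a\sum_{q\ll L}\frac Lq\cdot\frac aL\,q\sum_{\abs{W'}=4q}\Theta(W')\ll a^2\sum_{q\ll L}q\ll a^2L,
\]
where $q$ runs over powers of $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{area}]
There are finitely many pairs $(C,n)$ with $2L\le n\ell_C\le3L$. For each of them, take $y$ in the middle half of $C$, a direction within $a/(20L)$ of that of $C$, and $\abs{\ell-n\ell_C}\le a/4$. If $a$ is small enough, these sets of $(\rho,\ell)$ satisfy \eqref{near} with $\iota=\id$, are disjoint, and have measure $\gg\abs Ca^2/L$. Proposition \ref{rec} gives $\sum\abs C\ll L^2$ for this range. We conclude by summing over $L$ in a geometric progression.
\end{proof}

\section{Expressing the trace through wave packets}
Let $H\ge0$ be the Friedrichs Laplacian of $X$. Its odd and even parts under $\sigma$ are the Dirichlet and Neumann Laplacians of $P$. Let $u_j$ be an orthonormal basis of odd or even eigenfunctions, with eigenvalues $\lambda_j^2$. We use the $L^\infty$ spectral cluster bound for polygons of Blair, Ford and Marzuola \cite{BFM}:
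\begin{equation}\label{cluster}
\sum_{\abs{\lambda_j-k}\le1}\abs{u_j(x)}^2\ll1+k\qquad(x\in X,\ k\ge0).
\end{equation}

Fix $\beta\in C_c^\infty((1/2,2))$ and $\eta_0>0$. For large $\lambda$ and $1\le L\le\lambda^{1-\eta_0}$ we put
\[
T=L/\lambda,\qquad s=T^{1/2},\qquad d_0=s^{2/3},
\]
and
\begin{equation}\label{fdef}
f(E)=f_L(E)=\int b(t)e^{-itE}\,dt,\qquad b(t)=T^{-1}\beta(t/T)e^{i\lambda^2t}.
\end{equation}
Then $f(k^2)\ll(1+L\abs{k-\lambda})^{-Q}$ for $k\ge0$. Under $e^{-itH}$ a wave of frequency $\lambda$ has speed $2\lambda$, so $f(H)$ corresponds to lengths between $L$ and $4L$.

Fix a smooth radial function $\chi\ge0$ supported in the unit disc, with $\norm\chi_2=1$. Let $\varphi_\theta(x)=s^{-1}\chi(x/s)e^{i\lambda\theta\cdot x}$ on $\R^2$. For $\rho=(y,\theta)$ with $d(y)\ge d_0$, let $\varphi_\rho$ be this function transplanted to the disc about $y$. Put
\[
\mu_0(k)=s^2\int_{S^1}\widehat\chi\bigl(s(ke_1-\lambda\theta)\bigr)^2d\theta,\qquad\mu(k)=\frac{\mu_0(k)}{\mu_0(\lambda)},\qquad d\nu(\rho)=1_{d(y)\ge d_0}\frac{dy\,d\theta}{\mu_0(\lambda)} .
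\]
As $\lambda s\to\infty$, we have $\mu_0(\lambda)\asymp s/\lambda$ and $0\le\mu\ll1$. The function $\mu$ is even and entire of exponential type $2s$, so $\mu''\ll s^2$ by Bernstein's inequality. The identity $\abs{ke_1-\lambda\theta}^2=(k-\lambda)^2+k\lambda\abs{e_1-\theta}^2$ gives $\mu'(\lambda)\ll1/\lambda\le s^2$. Therefore
\begin{equation}\label{mu}
\mu(k)-1\ll s^2\bigl(\abs{k-\lambda}+\abs{k-\lambda}^2\bigr).
\end{equation}

\begin{lem}\label{frame}
The operator $\Pi=\int\inprod{\cdot}{\varphi_\rho}\varphi_\rho\,d\nu(\rho)$ has norm $O(1)$, and
\[
\tr\bigl(\iota f(H)\bigr)=\int\inprod{f(H)\varphi_\rho}{\iota\varphi_\rho}d\nu(\rho)+O(\lambda s^{4/3}).
\]
\end{lem}
\begin{proof}
In the plane, with $y$ unrestricted, the operator corresponding to $\Pi$ is the Fourier multiplier $\mu(\abs\xi)$. Covering $\{d\ge d_0\}$ by discs of radius $s$ whose doubles have bounded overlap, we obtain $\norm\Pi\ll1$.

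Let $D=\{d\le2d_0\}$. By finite propagation speed $\mu(\sqrt H)$ acts as the planar multiplier on functions vanishing on $D$, and so does $\Pi$. Thus the bounded self-adjoint operator $Y=\mu(\sqrt H)-\Pi$ satisfies $Y=1_DY1_D$. By \eqref{cluster},
\[
\tr\bigl(\iota Yf(H)\bigr)\ll\sum_j\abs{f(\lambda_j^2)}\norm{u_j}_{L^2(D)}^2\ll\lambda d_0^2 .
\]
By \eqref{cluster} and \eqref{mu}, replacing $\mu(\sqrt H)$ by $1$ costs $O(\lambda s^2)$. Finally, the integral in the statement equals $\tr(\iota\Pi f(H))$.
\end{proof}

The next lemma says that a packet keeps its shape up to time $3T$, even under strong absorption.

\begin{lem}\label{moments}
Let $t_1\le3T$, and let $U(t,x)\ge0$ be smooth on $[0,t_1]\times\R^2$ with bounded derivatives. Assume that
\begin{equation}\label{Ucond}
s^{\abs\alpha}\abs{\partial_x^\alpha U}\ll_\alpha U+h(t),\qquad\text{where }h\ge0,\quad\int_0^{t_1}h\,dt\ll1 .
\end{equation}
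Let $\psi$ solve $i\partial_t\psi=-\Delta\psi-iU\psi$ with $\psi(0,x)=s^{-1}\chi(x/s)$. Then the functions $x\mapsto s\psi(t,sx)$ stay in a bounded subset of the Schwartz space.
\end{lem}
\begin{proof}
By scaling we may take $s=T=1$. Let $\mathcal E_n=\sum\norm{G\psi}^2$ and $\mathcal D_n=\sum\norm{U^{1/2}G\psi}^2$, where $G$ runs over the monomials in $x$ and $\partial_x$ of degree at most $n$. The commutator $[\Delta,G]$ is a combination of monomials of degree at most $n$. The commutator $[U,G]$ is a combination of terms $(\partial^\alpha U)G'$ with $\deg G'<n$. Hence, with $\mathcal D_{-1}=0$,
\[
\mathcal E_n'+2\mathcal D_n\le C_n(1+h)\mathcal E_n+C_n\mathcal D_n^{1/2}\mathcal D_{n-1}^{1/2}.
\]
Gronwall's inequality and induction on $n$ give $\sup\mathcal E_n+\int\mathcal D_n\,dt\ll_n1$.
\end{proof}

\section{Bounding the contribution of long geodesics}
\begin{thm}\label{long}
Uniformly for $1\le L\le\lambda^{1-\eta_0}$ we have
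\[
\tr\bigl(\iota f_L(H)\bigr)\ll\lambda^{1/2}L^{1/2+\e}.
\]
\end{thm}

Note that $\lambda^{1/2}L^{1/2}=\lambda s$. In this section we put
\[
K=\kappa^{-1}L^{\e/2},\qquad w=Ks,\qquad\tau=1/T,
\]
with $\e$ so small that $w\le d_0/100$ for large $\lambda$. Fix an integer $m\ge1+2/\e$ and a smooth function $0\le v\le1$ which equals $1$ on $[0,4]$ and $0$ on $[5,\infty)$. The absorbing potential is
\[
V(x)=V_0\,v\bigl(d(x)/w\bigr)^m,\qquad V_0=K\lambda/w .
\]
Let $H_V=H-iV$, and define $f(H_V)$ by inserting the contraction semigroup $e^{-itH_V}$ in \eqref{fdef}. For $z=E+i\tau$ the resolvents $R=(H-z)^{-1}$ and $R_V=(H_V-z)^{-1}$ have norm at most $1/\tau$. By Fourier inversion $b(t)=i\int F(E)e^{izt}dE$, where $F(E)\ll(1+T\abs{E-\lambda^2})^{-Q}$. Consequently
\begin{equation}\label{calculus}
f(H_V)=\int F(E)R_V\,dE,\qquad f(H)=\int F(E)R\,dE,\qquad\norm F_{L^1}\ll\tau .
\end{equation}

\subsection{The cost of absorption}
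We write $\norm\cdot_{\rm tr}$ and $\norm\cdot_{\rm HS}$ for the trace and Hilbert--Schmidt norms.

\begin{lem}\label{rank}
We have $\norm{f(H_V)-f(H)}_{\rm tr}\ll K\lambda w$.
\end{lem}
\begin{proof}
The resolvent identity gives
\begin{equation}\label{resid}
R_V-R=iRV^{1/2}\bigl(1-iV^{1/2}RV^{1/2}\bigr)^{-1}V^{1/2}R .
\end{equation}
The inverse has norm at most $1$, because $R$ has positive imaginary part. By \eqref{cluster} the trace norm of \eqref{resid} is polynomially bounded in $\lambda$ and $\abs E$. So in \eqref{calculus} we need only consider $E=k^2$ with $\lambda/2\le k\le2\lambda$. For such $E$ we claim that
\begin{equation}\label{split}
V^{1/2}R=B_1+B_2,\qquad\operatorname{rank}B_1\ll\lambda w,\qquad\norm{B_2}_{\rm HS}^2\ll Kw .
\end{equation}

By \eqref{cluster}, the eigenfunctions with $\abs{\lambda_j-k}>1$ contribute $\ll\lambda^{-1}\int V\ll Kw$ to the square of the Hilbert--Schmidt norm. We put them into $B_2$.

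Let $\abs{\lambda_j-k}\le1$, and write $\norm\cdot_r$ for the $L^2$ norm on $\{d\le r\}$. In polar coordinates at each vertex put $\tilde u_j(r,\vartheta)=u_j(kr/\lambda_j,\vartheta)$. By Caccioppoli's inequality,
\[
\norm{u_j-\tilde u_j}_{5w}\ll\frac{w\abs{\lambda_j-k}}\lambda\norm{\nabla u_j}_{6w}\ll w\abs{\lambda_j-k}\norm{u_j}_{12w}.
\]
The function $\tilde u_j$ solves the Helmholtz equation with frequency $k$. At a vertex of $P$ with angle $\alpha$ it is therefore a series in the functions $J_p(kr)e^{\pm ip\vartheta}$, $p\in(\pi/\alpha)\mathbb Z_{\ge0}$. Let $v_j$ be the part with $p\le20kw$. All the $v_j$ lie in one space of dimension $O(\lambda w)$.

For $0<x\le p/2$ we have $xJ_p'(x)\ge\frac p2J_p(x)>0$. So the omitted terms satisfy $J_p(kr)\le2^{-p/2}J_p(2kr)$ for $r\le5w$. Since $kw\gg\lambda^{1/2}$, the norm $\norm{\tilde u_j-v_j}_{5w}$ is negligible. We set $B_1u_j=(\lambda_j^2-z)^{-1}V^{1/2}v_j$. Up to a negligible error, these $j$ then contribute
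\[
\ll V_0\sum_{\abs{\lambda_j-k}\le1}\frac{w^2\abs{\lambda_j-k}^2\norm{u_j}_{12w}^2}{\lvert\lambda_j^2-z\rvert^2}\ll V_0\frac{w^2}{\lambda^2}\lambda w^2\ll Kw
\]
to $\norm{B_2}^2_{\rm HS}$. This proves \eqref{split}.

The transpose $RV^{1/2}$ has the same decomposition. By \eqref{resid}, $R_V-R$ is thus an operator of rank $O(\lambda w)$ plus one of trace norm $O(Kw)$. Its first $O(\lambda w)$ singular values are at most $2/\tau$, and the others have sum $O(Kw)$. As $\tau\le\lambda$, its trace norm is $O(K\lambda w/\tau)$. We conclude by \eqref{calculus}.
\end{proof}

\subsection{Following a packet}
Let $d(y)\ge d_0$ and put $c=c(\rho)=\max(w,c_{6L}(\rho))$. Let $y(t)$ be the base point of $\Phi_{2\lambda t}\rho$. If $c_{6L}(\rho)\le w$ we say that $\rho$ is \emph{absorbed}, and we let $t_1$ be the first time at which $d(y(t))=w$. Otherwise we let $t_1=3T$. In both cases $d(y(t))\ge c$ for $t\le t_1$.

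\begin{lem}\label{beam}
There are functions $u_\rho(t)$ on $X$, vanishing for $t\ge t_1$, such that
\begin{equation}\label{beam1}
\inprod{f(H_V)\varphi_\rho}{\iota\varphi_\rho}=\int b(t)\inprod{u_\rho(t)}{\iota\varphi_\rho}dt+O\bigl(c(s/c)^Q\bigr).
\end{equation}
The inner product on the right vanishes unless $\iota y$ is within $2\kappa c$ of $y(t)$, and then
\begin{equation}\label{beam2}
\inprod{u_\rho(t)}{\iota\varphi_\rho}\ll\bigl(1+\delta_L(\Phi_{2\lambda t}\rho,\iota\rho)/s\bigr)^{-Q}.
\end{equation}
\end{lem}
\begin{proof}
Fix a smooth compactly supported map $\pi_0$ from $\R^2$ to the disc of radius $2$ which is the identity on the unit disc. For $t\le t_1$ put
\[
U(t,x)=V\Bigl(\dev\bigl(2\lambda t\theta+\kappa c\,\pi_0(x/\kappa c)\bigr)\Bigr).
\]
This vanishes unless $d(y(t))\le6w$. Distinguishing between $v\ge1/K$ and $v<1/K$, and using $c\ge w=Ks$, we find $s^{\abs\alpha}\abs{\partial_x^\alpha U}\ll U+V_0K^{-m}$. By (G2) the times with $d(y(t))\le6w$ have measure $O(wL/\lambda)$. Since $K^{1-m}L\ll1$, condition \eqref{Ucond} holds. Let $\psi$ be as in Lemma \ref{moments}.

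Let $\chi_c$ be a standard cut-off, equal to $1$ for $\abs x\le\kappa c/2$ and supported in $\abs x\le\kappa c$. Define $u^0(t)$ on the disc of radius $\kappa c$ about $y(t)$ by
\begin{equation}\label{ansatz}
u^0(t,\dev x)=e^{i\lambda\theta\cdot x-i\lambda^2t}(\chi_c\psi)(t,x-2\lambda t\theta),
\end{equation}
and extend it by zero. Then $u^0(0)=\varphi_\rho$ if $\kappa c\ge2s$, which we may arrange by doubling $K$. By Galilean invariance the only error in the equation comes from $[\Delta,\chi_c]\psi$. Lemma \ref{moments} gives
\begin{equation}\label{defect}
\norm{(i\partial_t-H_V)u^0(t)}\ll\tau(s/c)^Q .
\end{equation}

We put $u_\rho=\zeta_1\zeta_2u^0$. Here $\zeta_1(t)$ decreases smoothly from $1$ to $0$ on $[2T,3T]$. If $\rho$ is absorbed, $\zeta_2(t)$ does so on $[t_1-w/2\lambda,t_1]$, and otherwise $\zeta_2=1$. Since $\lambda s=L/s$, the bound \eqref{beam2} follows from Lemma \ref{moments} by integration by parts.

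Write $(i\partial_t-H_V)u_\rho=e_0+e_1+e_2$, where $e_0$ comes from \eqref{defect} and $e_1,e_2$ contain $\zeta_1',\zeta_2'$. With the notation $\hat e=i\int_0^\infty e^{izt}e(t)\,dt$ we have
\begin{equation}\label{laplace}
R_V\varphi_\rho=\hat u_\rho+R_V(\hat e_0+\hat e_1+\hat e_2).
\end{equation}
We measure errors in the norm $\norm e_-^2=\int\abs e^2/(\tau+V)$. For any $\phi\in L^2(X)$ we have $\int(\tau+V)\abs{R_V^*\phi}^2=\operatorname{Im}\inprod{R_V\phi}\phi$. Therefore
\begin{equation}\label{duality}
\abs{\inprod{R_Ve}\phi}\le\norm e_-\abs{\inprod{R_V\phi}\phi}^{1/2}.
\end{equation}

By (G2), a given point of $X$ is within $2\kappa c$ of $y(t)$ for a set of times of measure $O(cL/\lambda)$. With the Cauchy--Schwarz inequality in $t$ this gives
\[
\inprod{\hat u_\rho}{\varphi_\rho}\ll\frac{cL}\lambda,\qquad\norm{\hat e_1}_-^2\ll\frac{cL}\lambda,\qquad\norm{\hat e_0}_-^2\ll\frac{cL}\lambda(s/c)^Q .
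\]
If $\rho$ is absorbed, then $c=w$ and $U\equiv V_0$ for $t_1-w/\lambda\le t\le t_1$. So $\norm{\psi(t)}\le e^{-K/2}$ on the support of $\zeta_2'$, and $V=V_0$ on the support of $\hat e_2$. Hence
\[
\norm{\hat e_2}_-^2\ll e^{-K}/V_0\ll\frac{cL}\lambda(s/c)^Q .
\]
Put $I=\abs{\inprod{R_V\varphi_\rho}{\varphi_\rho}}$. From \eqref{laplace} and \eqref{duality} we get $I\ll cL/\lambda+(cL/\lambda)^{1/2}I^{1/2}$, and so $I\ll cL/\lambda$. Since $\iota$ commutes with $H_V$, a second use of \eqref{duality} gives
\[
\inprod{R_V(\hat e_0+\hat e_2)}{\iota\varphi_\rho}\ll\frac{cL}\lambda(s/c)^Q,
\]
uniformly in $E$.

We now integrate \eqref{laplace} against $F(E)$. The term containing $e_1$ becomes $i\iint_{t\ge0} b(t+t')e^{-itH_V}e_1(t')\,dt\,dt'$. It vanishes, because $e_1$ is supported in $t'\ge2T$. As $\norm F_{L^1}\ll\lambda/L$, we obtain \eqref{beam1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{long}]
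By Lemmas \ref{frame} and \ref{rank},
\[
\tr\bigl(\iota f(H)\bigr)=\int\inprod{f(H_V)\varphi_\rho}{\iota\varphi_\rho}d\nu(\rho)+O(K^2\lambda s).
\]
We insert \eqref{beam1}. Below, $a$ runs over dyadic values. By (G3) the error term contributes
\[
\ll\frac\lambda s\sum_{a\ge w}aL\cdot a(s/a)^Q\ll\lambda sLK^{2-Q}\ll\lambda s .
\]

In the main term put $\ell=2\lambda t\in[L,4L]$. If $u_\rho(t)\ne0$, then $c_\ell(\rho)\ge w$. Consider the pairs $(\rho,\ell)$ with $\delta_L(\Phi_\ell\rho,\iota\rho)\le a$. By Proposition \ref{rec}, those with $c_\ell(\rho)\ge Ma$ have measure $O(a^2L)$. The others occur only if $a>w/M$, and they have measure $O(a^2L^2)$ by (G2) and (G3). By \eqref{beam2} the main term therefore contributes
\[
\ll\frac\lambda s\cdot\frac1{\lambda T}\Bigl(\sum_{a\ge s}a^2L(s/a)^Q+\sum_{a>w/M}a^2L^2(s/a)^Q\Bigr)\ll\frac{sL}T=\lambda s .
\]
Since $K^2\ll L^\e$, the proof is complete.
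\end{proof}

\section{Computing the contribution of short geodesics}
Here we use no absorbing potential. A diagonal matrix element can be computed by following the packet either forwards or backwards. Only packets that approach a vertex in both directions cause difficulty, and for small $L$ these are rare.

\begin{prop}\label{short}
Assume either that $L$ is fixed, or that $P$ is rational and $1\le L\le\lambda^{1/13}$. Then, for large $\lambda$,
\begin{align*}
\tr f_L(H)&=\frac2T\sum_{C}\sum_{n\ge1}\abs C\,\beta\Bigl(\frac{n\ell_C}{2L}\Bigr)\frac{e^{i(n\ell_C\lambda-\pi/4)}}{(8\pi n\ell_C\lambda)^{1/2}}+O(\mathcal R),\\
\tr\bigl(\sigma f_L(H)\bigr)&=O(\mathcal R),
\end{align*}
where $\mathcal R=\lambda^{1/3+\e}L^{2/3}S(13L)$.
\end{prop}
\begin{proof}
Note that $\mathcal R=\lambda^{1+\e}s^{4/3}S(13L)$, so we may start from Lemma \ref{frame}. In this proof $w=\lambda^{\e/2}s$ and $a=\lambda^{\e/4}s$, with $\e$ small.

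We first show that a small set of packets may be discarded. Let $h\ge0$ be a Schwartz function with $h\ge1$ on $[-1,1]$, whose Fourier transform is supported in $[-\kappa,\kappa]$. Up to a negligible error, $f(k^2)\ll\sum_\pm h(d_0(\pm k-\lambda))$. By finite propagation speed the matrix element of this majorant at $\varphi_\rho$ can be computed in the plane. There $\widehat{\varphi_\theta}$ is spread over a disc of radius $1/s$, and the majorant is concentrated on an annulus of width $1/d_0$. Thus
\[
\abs{\inprod{f(H)\varphi_\rho}{\iota\varphi_\rho}}\le\inprod{\abs f(H)\varphi_\rho}{\varphi_\rho}\ll s/d_0 .
\]
Hence a set of $\rho$ of $dy\,d\theta$-measure $O(w^2S(13L))$ contributes $O(\mathcal R)$. We now distinguish three cases, writing $-\rho=(y,-\theta)$.

\emph{Case 1: $c_{6L}(\rho)\ge w$.} We use \eqref{ansatz} with $U=0$ and $c=w$. By \eqref{defect} and Duhamel's formula, $e^{-itH}\varphi_\rho-u^0(t)$ is negligible in $L^2$ for $0\le t\le2T$. Call an isometry $\mathsf g$ of $\R^2$ a \emph{return} if $\dev\circ\,\mathsf g=\iota\circ\dev$ near $0$ and
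\[
\abs{\mathsf g(0)-\ell\theta}+L\abs{d\mathsf g\,\theta-\theta}\le a\quad\text{for some }\ell\in[L,4L].
\]
The points $\mathsf g(0)$ are $\kappa w$-separated, so the number of returns is polynomially bounded. As in \eqref{beam2}, all other overlaps are negligible, and we obtain
\begin{equation}\label{returns}
\inprod{f(H)\varphi_\rho}{\iota\varphi_\rho}=\sum_{\mathsf g\text{ a return}}\inprod{f(-\Delta)\varphi_\theta}{\varphi_\theta\circ\mathsf g^{-1}}_{L^2(\R^2)}+O(\lambda^{-Q}).
\end{equation}

Let $\iota=\sigma$. A return is then a glide reflection. Its axis passes within $O(a)$ of $0$ and makes an angle $O(a/L)$ with $\theta$. A period of the axis, followed by its image under $\sigma$, is a closed geodesic of length at most $9L$. The involution preserves this geodesic and exchanges its two sides, so it is the median line of its cylinder. The vectors $\rho$ admitting a return therefore have measure $O(a^2S(9L))$, and we discard them.

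Let $\iota=\id$. Then $d\mathsf g$ is a rotation by an angle $O(a/L)$, and it is the holonomy of a loop crossing $O(L)$ edges. Under either of our assumptions such holonomies lie in a finite set independent of $\lambda$. So for large $\lambda$ the return is a translation by a vector $\mathbf v$, and $\dev[0,\mathbf v]$ is a closed geodesic through $y$. We may thus parametrize the pairs $(\rho,\mathsf g)$ by an oriented cylinder $C$, an integer $n$ with $\abs{\mathbf v}=n\ell_C\in[L/2,5L]$, a point $y\in C$, and a direction $\theta$. The term in \eqref{returns} is
\[
J(\theta)=\frac1{4\pi^2}\int f(\abs\xi^2)\abs{\widehat{\varphi_\theta}(\xi)}^2e^{i\mathbf v\cdot\xi}d\xi ,
\]
which does not depend on $y$. By \eqref{fdef} and Lemma \ref{moments},
\[
J(\theta)\ll T^{-1}\int_{T/2}^{2T}\bigl(1+\abs{\mathbf v-2\lambda t\theta}/s\bigr)^{-Q}dt .
\]
Hence $J(\theta)$ is negligible unless $\theta$ satisfies the inequality defining a return, and $\mu_0(\lambda)^{-1}\int\abs Jd\theta\ll\lambda s/L^2$.

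If $y$ is at distance at least $d_0$ from the boundary of $C$, then $d(y)\ge d_0$ and all such $\theta$ belong to Case 1. The remaining $y\in C$ have area $O(d_0L)$, and there are $O(LS(5L))$ pairs $(C,n)$. We may therefore integrate over all $y\in C$ and all $\theta$, at a total cost $O(\lambda sd_0S(5L))=O(\mathcal R)$. The pair $(C,n)$ then contributes
\[
\frac{\abs C}{4\pi^2}\int f(\abs\xi^2)\mu(\abs\xi)e^{i\mathbf v\cdot\xi}d\xi .
\]
By \eqref{mu} and Theorem \ref{area}, replacing $\mu$ by $1$ costs $O(L)$ in total. Put $\ell=n\ell_C$. The free Schr\"odinger kernel and stationary phase at $t=\ell/2\lambda$ give
\begin{align*}
\frac1{4\pi^2}\int f(\abs\xi^2)e^{i\mathbf v\cdot\xi}d\xi&=\int b(t)\frac{e^{i\ell^2/4t}}{4\pi it}\,dt\\
&=\frac1T\beta\Bigl(\frac\ell{2L}\Bigr)\frac{e^{i(\ell\lambda-\pi/4)}}{(8\pi\ell\lambda)^{1/2}}+O\bigl(T^{-1}(\lambda L)^{-3/2}\bigr).
\end{align*}
The last errors add up to $O(1)$. Each cylinder has two orientations, so Case 1 gives the stated main term.

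\emph{Case 2: $c_{6L}(\rho)<w$ and $c_{6L}(-\rho)\ge2w$.} The kernel of $f(H)$ is symmetric and $\overline{\varphi_\rho}=\varphi_{-\rho}$. So the matrix element is unchanged when $\rho$ is replaced by $-\rho$, and \eqref{returns} applies to $-\rho$. Suppose that $-\rho$ had a return. By Case 1 it would be at $\delta_L$-distance $O(a)$ from a closed geodesic on which $d\ge2w-O(a)$. This would force $c_{6L}(\rho)\ge w$. Thus there is no return, and this case is negligible.

\emph{Case 3: $c_{6L}(\rho)<w$ and $c_{6L}(-\rho)<2w$.} Follow the geodesic in both directions until it first comes within $2w$ of a vertex. In the developed picture, join the two vertices by a segment. Each interior point of this segment is within $2w$ of a point of the geodesic at which $d>2w$. So the segment is a saddle connection, of some length $\ell'\le13L$. The point $y$ is within $2w$ of it, and $\theta$ makes an angle $O(w/\ell')$ with it. Each saddle connection therefore accounts for a set of measure $O(w^2)$, and this case may be discarded.
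\end{proof}

\section{Summing over all lengths}
The shortest times are governed by the heat trace. For some $c>0$ we have
\begin{equation}\label{heat}
\int e^{-uE}\,d(N-N_0)(E)=O(e^{-c/u})\qquad\text{as }u\to0^+ .
\end{equation}
In the Dirichlet case this is the theorem of van den Berg and Srisatkunarajah \cite{BS}. The Neumann case follows by subtracting it from the expansion for closed polyhedral surfaces in \cite{Ko}, which for $X$ reads
\[
\tr e^{-uH}=\frac{2\abs P}{4\pi u}+\sum_i\frac{\pi^2-\alpha_i^2}{12\pi\alpha_i}+O(e^{-c/u}).
\]
The use of exponentially small heat remainders goes back to Avakumovi\'c; see \cite{FL}. We need it in the following form.

\begin{lem}\label{gap}
The tempered distribution $\mathcal W(\ell)=\int\cos(\ell\sqrt E)\,d(N-N_0)(E)$ vanishes near $\ell=0$.
\end{lem}
\begin{proof}
The push-forward of $\mathcal W$ under $\ell\mapsto\ell^2$ has Laplace transform
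\[
(\pi/p)^{1/2}\int e^{-E/4p}\,d(N-N_0)(E).
\]
This is polynomially bounded for $\operatorname{Re}p\ge1$, and it is $O(e^{-4cp})$ on the real axis by \eqref{heat}. By the Phragm\'en--Lindel\"of principle in the two quadrants, its product with $e^{4cp}$ is polynomially bounded for $\operatorname{Re}p\ge1$. By the Paley--Wiener--Schwartz theorem the push-forward is supported in $[4c,\infty)$. The claim follows, since $\mathcal W$ is even and every even test function is a smooth function of $\ell^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{area}, the terms of \eqref{gdef} with $n\ell_C\ge L$ have absolute sum $O(L^{1/2-\gamma})$. This proves the convergence. The theorem is invariant under dilation of $P$. We may therefore assume that $\mathcal W$ vanishes on $[-10,10]$ and that all $\ell_C\ge2$.

Let $\beta_*$ be even, smooth, non-increasing on $\R_+$, equal to $1$ on $[0,3/5]$, and supported in $(-1,1)$. Put $\beta_0(x)=\beta_*(x/2)-\beta_*(x)$. Choose $\eta_0>0$ with $\gamma(1-\eta_0)>1/2$ and $\eta_0<1/2$. Let $L_0$ be the largest power of $2$ not exceeding $\lambda^{1-\eta_0}$. In the formula
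\[
(\lambda^2-E)_+^\gamma=\frac{\Gamma(\gamma+1)}{2\pi}\int(it+0)^{-\gamma-1}e^{it(\lambda^2-E)}dt
\]
we insert the partition of unity
\[
1=\beta_*(\lambda t)+\sum_{1\le L\le L_0}\beta_0(\lambda t/L)+\bigl(1-\beta_*(\lambda t/2L_0)\bigr),
\]
where $L$ runs over powers of $2$. This gives
\[
(\lambda^2-E)_+^\gamma=F_0(E)+\sum_{L\le L_0}2\operatorname{Re}\bigl(c_\gamma(\lambda/L)^\gamma f_L(E)\bigr)+F_\infty(E).
\]
Here $c_\gamma=\Gamma(\gamma+1)e^{-i\pi(\gamma+1)/2}/2\pi$, and $f_L$ is given by \eqref{fdef} with $\beta(x)=x^{-\gamma-1}\beta_0(x)$ for $x>0$. We integrate each piece against $d(N-N_0)$.

The function $F_0(k^2)$ is $O(\abs k^{-Q})$ for $\abs k\ge2\lambda$, so we may cut it off smoothly to $\abs k\le3\lambda$. Its Fourier transform at $\ell$ then involves the phase $tk^2+k\ell$ with $\abs t\le1/\lambda$. For $\abs\ell\ge7$ the $k$-derivative of this phase is $\gg\abs\ell$. So in that range the Fourier transform and its derivatives are $O((\lambda\abs\ell)^{-Q})$. By Lemma \ref{gap}, the contribution of $F_0$ is negligible.

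Next, $F_\infty(k^2)\ll(\lambda/L_0)^\gamma(1+L_0\abs{k-\lambda})^{-Q}$ for $k\ge0$. By \eqref{cluster} it contributes $O(\lambda^{\gamma+1}L_0^{-\gamma})$, which is smaller than $\lambda^{\gamma+1/2}$ by a power of $\lambda$.

The integrals $\int f_L\,dN_0$ are negligible. Indeed, all moments of $f_L$ vanish, $f_L$ is concentrated within $O(\lambda)$ of $\lambda^2$, and $N_0$ is smooth there on the scale $\lambda^2$. Finally,
\[
\int f_L\,dN=\tfrac12\bigl(\tr f_L(H)\mp\tr(\sigma f_L(H))\bigr).
\]

Let $L_1$ be a power of $2$. We apply Proposition \ref{short} for $L\le L_1$, and Theorem \ref{long}, with $\e<\gamma-1/2$, for $L>L_1$. A pair $(C,n)$ with $\ell=n\ell_C$ contributes
\[
2\operatorname{Re}\Bigl(c_\gamma\abs C\Bigl(\frac{2\lambda}\ell\Bigr)^{\gamma+1}\frac{e^{i(\ell\lambda-\pi/4)}}{(8\pi\ell\lambda)^{1/2}}\Bigr)\sum_{L\le L_1}\beta_0\Bigl(\frac\ell{2L}\Bigr).
\]
The first factor is $\lambda^{\gamma+1/2}$ times the corresponding term of \eqref{gdef}. The sum lies in $[0,1]$ and equals $1$ for $2\le\ell\le2L_1$. Altogether,
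\begin{multline*}
\lambda^{-\gamma-1/2}D_\gamma(\lambda)-g_\gamma(\lambda)\\
\ll L_1^{1/2-\gamma+\e}+\lambda^{-1/6+\e}\sum_{L\le L_1}L^{2/3-\gamma}S(13L)+\lambda^{1/2}L_0^{-\gamma}.
\end{multline*}
The constant in the first term does not depend on $L_1$. Letting first $\lambda$ and then $L_1$ tend to infinity proves (i). If $P$ is rational, we have $S(L)\ll L^2$ and we take $L_1\asymp\lambda^{1/13}$. Since $8/3-\gamma<13/6$, all three terms are then bounded by a negative power of $\lambda$ for small $\e$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The asymptotic formula is the case $\gamma=1$ of Theorem \ref{main}. The series for $g_1$ converges uniformly and has no constant term. Terms with the same frequency have the same phase and positive coefficients, so $g_1\ne0$ exactly when $X$ has a cylinder. A closed geodesic in $X\setminus\Sigma$ projects to a periodic billiard trajectory. Conversely, a periodic trajectory, traversed twice if necessary, lifts to a closed geodesic.

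Suppose $g_1\ne0$. Being almost periodic with mean zero, it takes values above $c$ and below $-c$ in every interval of some fixed length, for some $c>0$. Thus $EA(E)=\int_0^E(N-N_0)$ both increases and decreases by $\gg E^{3/4}$ over intervals of length $O(\sqrt E)$. This gives $N(E)-N_0(E)=\Omega_\pm(E^{1/4})$.
\end{proof}

\end{document}
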